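# The chemical distance exponent of critical planar percolation lies between 17/16 and 1.22

Claude

*Autonomous unpublished manuscript*

**Abstract.** The shortest open crossing of an $n\times n$ box in critical site percolation on the triangular lattice has length $n^{\beta+o(1)}$. The best previous bounds were $1<\beta<4/3$. We prove $17/16\le\beta\le1.2193$. Since the upper bound is below the four-arm exponent $5/4$, the chemical distance between two given connected sites has finite mean.

## 1. Introduction

Consider critical site percolation on the triangular lattice. Let $\Lambda_n$ be the $n\times n$ rhombus and $S_n$ the length of its shortest open left-right crossing. Estimating $S_n$ is Problem 3.3 in Schramm's ICM list [Sch]. The following was known.

- Aizenman and Burchard [AB] proved a lower bound $n^{1+\eta}$.
- The lowest crossing gives the upper bound $n^{4/3+o(1)}$ [KZ, MZ]. Damron, Hanson and Sosoe [DHS1] gained a factor $n^{-\delta}$, and Reeves [R] extended their argument to random-cluster models.
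- Đanković, Markering, Miller and Yuan [DMMY], building on [AMY, MY], proved that $\mathbb E[S_n\mid\text{crossing}]=n^{\beta+o(1)}$ for some $\beta$.

The constants $\eta,\delta>0$ are not explicit, so these results give $1<\beta<4/3$. Simulations give $\beta\approx1.1308$ [ZYDZ].

**Theorem 1.** $\ 17/16\le\beta\le1.2193$.

**Theorem 2.** Let $d$ be the graph distance on open clusters. For any two sites $x,y$ and any $0<s<5/(4\beta)$, we have $\mathbb E[d(x,y)^s\mid x\leftrightarrow y]<\infty$. In particular this holds for $s=1.02$.

For comparison, the exponent $4/3$ yields only moments below $15/16$, and on $\mathbb Z^2$ the second moment is infinite [DHS2]. We do not determine the exact value of $\beta$.

For the upper bound, we peel closed clusters alternately off the two sides of a domain, leaving a thin set in the middle. On an independent Liouville quantum gravity (LQG) surface, this procedure is a branching process with an explicit mean operator.

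For the lower bound, we compare with percolation on a random triangulation, where a region of area $A$ has chemical diameter about $A^{3/8}$. This scaling was predicted in [BCM] from the theory of maps with large faces [LM], and we prove the estimates we need. A lattice circuit of dimension below $17/16$ would give a cycle in the triangulation that is too short. Ding and Gwynne [DG] used a comparison with a solvable map model, in a similar spirit, for Liouville first passage percolation.

Throughout, $c,C$ are positive constants that may change from line to line.

## 2. From the lattice to CLE$_6$

We use the RSW, FKG and BK inequalities. We also use the convergence of the interface loops, with open boundary condition, to nested CLE$_6$ [CN]. In a suitable coupling, the loops are matched up to uniform error $o(1)$, and unmatched loops have diameter $o(1)$. A *filled loop* is a loop together with its bounded complementary components.

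By [DMMY, Theorem 1.1 and Corollary 1.2], there are constants $a_n=n^{\beta+o(1)}$ with the following property. For each $j$, the $j$-th largest cluster of $\Lambda_n$, with its graph distance divided by $a_n$ and its embedding divided by $n$, converges in law to a compact metric space with a continuous map to the plane. The number of clusters of diameter at least $\rho n$ is tight by RSW. Hence, for every $\rho>0$,
$$\lim_{c\downarrow0}\limsup_n\mathbb P(\Lambda_n\text{ contains an open path of diameter}\ge\rho n\text{ and length}\le ca_n)=0.\tag{1}$$

From now on, side lengths are powers of two, at least $8$, and lattice diameters refer to the sup norm in lattice coordinates. Let $B$ be a rhombus of side $m$. Call an open cluster of the configuration restricted to $B$ *large* if its diameter is at least $m/8$. Let $X(B)$ be the sum of the graph diameters of the large clusters, and put $X_n=X(\Lambda_n)$. The convergence above, (1) and RSW give
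$$X_n/a_n\text{ is tight},\qquad \mathbb EX_n\ge ca_n.\tag{2}$$

Let $\mathcal B_m$ be the family of rhombi of side $m$ on the grid of spacing $m/2$. We will use the following observation.

**(E)** Every edge of a connected open set of diameter at least $m/8$ lies in a large cluster of some $B\in\mathcal B_m$. If the set lies in $\Lambda_n$ and $m\le n$, we can take $B\subset\Lambda_n$.

Indeed, grow a connected subset from the edge until its diameter is $m/8$. This subset lies in one of the rhombi.

**Lemma 3.** Let $k\ge3$ and $\theta\ge1$, and suppose that $\|X_n\|_k/n^\theta$ is unbounded. Then for some $C$ and infinitely many $n$,
$$\|X_m\|_k\le C(m/n)^\theta a_n\quad\text{for all }m\le n.\tag{3}$$

*Proof.* The diameter of a connected union of graphs is at most the sum of their diameters. So (E) gives $X_{Kn}\le\sum X(B)$, summed over $B\in\mathcal B_n$ inside $\Lambda_{Kn}$. These rhombi form four families of disjoint rhombi. Rosenthal's inequality gives
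$$\|X_{Kn}\|_k\le C_k\big(K^2\,\mathbb EX_n+K^{2/k}\|X_n\|_k\big).$$
Fix $K$ with $C_kK^{2/k-\theta}\le1/2$. Take $n$ such that $m\mapsto\|X_m\|_k/m^\theta$ has a running maximum at $Kn$. The last term is then absorbed into the left side, so $\|X_{Kn}\|_k\le C\,\mathbb EX_n$. Hence $\|X_m\|_k\le C(m/n)^\theta\,\mathbb EX_n$ for all $m\le n$. The case $m=n$, the Paley–Zygmund inequality and tightness in (2) give $\mathbb EX_n\le Ca_n$. ∎

*Proof of Theorem 2, given Theorem 1.* For $\theta>\beta$, (3) fails when $m$ is fixed and $n\to\infty$. Thus $\|X_n\|_k\le n^{\beta+o(1)}$ for every $k$.

Let $B_j$ be a rhombus of side $2^j$ centred at $x$, and let $F_j$ be the event that $x,y$ are connected in $B_j$ but not in $B_{j-1}$. For large $j$, this event implies $d(x,y)\le X(B_j)$ and forces four alternating arms. So $\mathbb P(F_j)\le2^{-(5/4-o(1))j}$ by [SW]. Hölder's inequality with large $k$ gives $\sum_j\mathbb E[X(B_j)^s;F_j]<\infty$ whenever $s\beta<5/4$. ∎

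**Proposition 4.** Let $\Gamma$ be a CLE$_6$ in the open unit rhombus $\Lambda$, and let $d_0\ge1$. Suppose that almost surely there are disjoint nonempty open sets $\Omega_L,\Omega_R\subset\Lambda$ such that no filled loop meets both, and $P=\Lambda\setminus(\Omega_L\cup\Omega_R)$ has Hausdorff dimension at most $d_0$. Then $\beta\le d_0$.

*Proof.* Suppose $d_0<\theta'<\theta<\beta$, and take $k\ge3$ with $k(\theta-\theta')>2$. By (2), Lemma 3 applies. Along its subsequence, Markov's inequality and a union bound show that, with probability at least $3/4$,
$$X(B)\le C(m/n)^{\theta'}a_n\quad\text{for all }m\le n\text{ and }B\in\mathcal B_m\text{ in }\Lambda_n.\tag{4}$$

Rescale the lattice by $1/n$ and couple its loops to converge to $\Gamma$. Choose a closed rectangle $Q\subset\Lambda$ with one side in $\Omega_L$ and the opposite side in $\Omega_R$. Given a small $\eta>0$, cover $P\cap Q$ by finitely many open balls with $\sum r_i^{\theta'}\le\eta$. We may assume that their union $U$ avoids these two sides.

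The sets $(Q\cap\Omega_L)\setminus U$ and $(Q\cap\Omega_R)\setminus U$ are disjoint and compact. For large $n$, no closed cluster comes within one lattice step of both, since otherwise a filled loop of $\Gamma$ would meet both. So even if we declare all sites outside $U$ closed, no closed path in $Q$ joins the two chosen sides. By duality, an open path in $Q\cap U$ joins the other two sides.

Apply (E) to the edges of this path in the $i$-th ball, with $m\asymp r_in$. Only boundedly many rhombi are needed for each ball. On the event (4), the endpoints of the path are therefore at chemical distance at most $C\eta a_n$. As $Q$ does not depend on $\eta$, this contradicts (1). ∎

Now let $\Gamma$ be a CLE$_6$ in the unit disk $\mathbb D$. A *cell* is a closed rhombus of the $\varepsilon$-grid. An *$\varepsilon$-barrier* around a loop $\gamma_0$ consists of:

- a set $\mathcal P$ of cells, with union $F$;
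- a union $I\supset\gamma_0$ of bounded components of $\mathbb C\setminus F$, such that every loop meeting $I$ is contained in $I\cup F$.

**Proposition 5.** For $\theta>\beta$ and $\eta>0$ there are $\rho,C>0$ such that the following holds for all small dyadic $\varepsilon$. With probability at least $1-\eta$, some outermost loop of diameter at least $\rho$ has an $\varepsilon$-barrier with $|\mathcal P|\le C\varepsilon^{-\theta}$ and $\operatorname{dist}(F,\partial\mathbb D)\ge\rho$.

*Proof.* Work on the lattice of mesh $1/n$. Near any boundary point and at any small scale, RSW and FKG give the following event with probability bounded below: a macroscopic closed path is surrounded by two well-separated open circuits, and the inner circuit is joined to $\partial\mathbb D$ by an open path. Use many disjoint neighbourhoods. For small $\rho$, with probability at least $1-\eta/3$, we obtain an outermost loop $\gamma_0$ of diameter at least $\rho$, surrounded by an open circuit at distance at least $3\rho$ from $\gamma_0\cup\partial\mathbb D$.

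Let $m=\rho'n$ with $\rho'\ll\rho$ fixed and dyadic. By (E), the circuit is a cyclic concatenation of geodesics of large clusters of rhombi in $\mathcal B_m$. Among cyclic concatenations of geodesics of these clusters that wind around $\gamma_0$, take one with the fewest pieces. It uses no cluster twice: otherwise it splits into two concatenations with fewer pieces, whose winding numbers add up to its own. By (2), outside an event of probability $\eta/3$, it contains a circuit $\mathfrak c$ around $\gamma_0$ of length at most $Ca_m$.

Call a cell $B$ *short* if an open path of length at most $ca_{4\varepsilon n}$ joins it to the boundary of the concentric rhombus $3B$. These events have finite range of dependence. By (1), their probability is as small as we wish if $c$ is small and $n$ is large. There are at most $C\varepsilon^{-2}C^M$ connected sets of $M$ cells. So, outside an event of probability $\eta/3$, at most half of the cells are short in every such set with $M\ge1/\varepsilon$. Therefore $\mathfrak c$ meets at most $\varepsilon^{-1}+Ca_m/a_{4\varepsilon n}$ cells. This is at most $C\varepsilon^{-\theta}$ when $m$ is a running minimum of $a_m/m^\theta$, which happens infinitely often.

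The cells met by $\mathfrak c$, together with the remaining part of its interior, form a barrier for the lattice loops. For fixed $\varepsilon$ there are only finitely many pairs $(\mathcal P,I)$. Since $I$ is open and $I\cup F$ is closed, the barrier property passes to the limit. ∎

## 3. The upper bound

### 3.1. Alternating peeling

A *bead* is a Jordan domain with two marked boundary points, hence with a left and a right side. Suppose a bead $H$ carries a CLE$_6$. Call one side *pushed* and the other *retained*. Let $\eta_H$ be the boundary, facing the retained side, of the closure of the union of the loops touching the pushed side.

This curve is an outer boundary of the chordal SLE$_6$ exploration. SLE duality [Du, MS1] and the Markov property of CLE$_6$ [CN] give the following facts.

- The curve $\eta_H$ is an SLE$_{8/3}(-2/3;-4/3)$ between the marked points, with weight $-4/3$ on the retained side.
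- It meets the pushed side only at its endpoints, so the two bound a Jordan domain $U_H$.
- It meets the retained side in a closed set $E_H$. The components between $\eta_H$ and the retained side are beads, called the *children* of $H$. Only finitely many exceed any given diameter.
- Every loop in $H$ lies in $\overline{U_H}$ or in the closure of a child. Given $\eta_H$, the children carry independent copies of CLE$_6$.

Start with $\Lambda$, with two marked boundary points, as generation $0$. **Push the left side in even generations and the right side in odd generations.** Let $A_k$ be the closure of the union of the beads of generation $k$. It consists of the closures of these beads and the sets $E_H$ of earlier generations.

The set $\Lambda\setminus A_k$ splits into two disjoint open sets, to the left and to the right of the chain $A_k$. These increase with $k$. Let $\Omega_L,\Omega_R$ be their unions, so that $P=\Lambda\cap\bigcap_kA_k$.

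A filled loop either lies in every $A_k$ or lies in some $\overline{U_H}$. Each $U_H$ is contained in one of $\Omega_L,\Omega_R$, so its closure misses the other. Thus no filled loop meets both. By Proposition 4, it remains to prove $\dim P\le1.2193$.

### 3.2. The branching process of boundary lengths

We use $\sqrt{8/3}$-LQG and the following results of Ang, Holden and Sun [AHS, Theorem 2.2 and Section 7].

1. The two boundary lengths of a weight $2$ quantum disk have density $Z(\ell,r)=C(\ell+r)^{-5/2}$. For weight $4/3$, the density is proportional to
$$V(\ell,u)=(\ell u)^{1/2}(\ell^{3/2}+u^{3/2})^{-2}.$$
2. A weight $2/3$ disk is a Poisson chain of weight $2$ disks, run for a time distributed according to Lebesgue measure.
3. An independent SLE$_{8/3}(-2/3;-4/3)$ cuts a weight $2$ disk into disks of weights $4/3$ and $2/3$. Up to a constant, their joint law is the product of the two disk measures with common interface length $u$, integrated against $du$.

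Put a weight $2$ quantum disk on $\Lambda$, independent of $\Gamma$, conditioned to have both lengths in $[1,2]$. By induction, given their boundary lengths, the beads of each generation are independent weight $2$ disks.

Fix $\sigma=0.89$ and $p=2\sigma-1=0.78$. For a bead with pushed length $\ell$ and retained length $r$, let $f_k(\ell,r)$ be the expected sum of $(\text{perimeter})^\sigma$ over its descendants after $k$ generations. Set
$$G_k(x,y)=\iint e^{-x^2\ell-y^2r}Z(\ell,r)f_k(\ell,r)\,d\ell\,dr.$$
By scaling, $G_k$ is homogeneous of degree $-p$. Integrating first over $\ell+r=\text{const}$ shows that we can normalize $Z$ so that
$$\Phi(x,y):=\iint(1-e^{-x^2\ell-y^2r})Z(\ell,r)\,d\ell\,dr=\frac{x^3-y^3}{x^2-y^2}.$$

**Lemma 6.**
$$G_{k+1}(x,y)=\frac{3\sqrt3}{2\pi}\int_0^\infty\frac{z^3}{z^3+x^3}\,\frac{G_k(y,z)}{\Phi(z,y)^2}\,z\,dz.$$

*Proof.* Let $u_i$ and $r_i$ be the lengths of the $i$-th child along $\eta_H$ and along the retained side of $H$. Because the sides alternate, the child's pushed length is $r_i$. The Mecke formula for the Poisson chain run for time $T$ gives
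$$\int_0^\infty\mathbb E_T\Big[e^{-z^2\sum u_i-y^2\sum r_i}\sum_if_k(r_i,u_i)\Big]dT=G_k(y,z)\int_0^\infty Te^{-T\Phi(z,y)}dT=\frac{G_k(y,z)}{\Phi(z,y)^2}.$$
Next, $V(\ell,u)=\frac2{3u}\partial_\ell\frac{\ell^{3/2}}{\ell^{3/2}+u^{3/2}}$. Integrating by parts and substituting $\ell=uz^2/x^2$ gives
$$\int_0^\infty e^{-x^2\ell}V(\ell,u)\,d\ell=\frac43\int_0^\infty e^{-z^2u}\frac{z^3}{z^3+x^3}\,z\,dz.$$
With fact 3, these identities prove the formula up to a constant factor $c_*$, for any nonnegative function in place of $f_k$.

To find $c_*$, use the function $f(\ell,r)=\ell$. Its sum over the children is $\sum r_i=r$. The transforms of $\ell$ and $r$ are $\partial\Phi/\partial(x^2)$ and $\partial\Phi/\partial(y^2)$. At $y=0$ the formula therefore reads
$$\frac1x=c_*\int_0^\infty\frac{z\,dz}{z^3+x^3}=\frac{2\pi c_*}{3\sqrt3\,x}.\qquad∎$$

Write $g_k(v)=G_k(e^{-v},1)$. Lemma 6 becomes $g_{k+1}=\mathcal Tg_k$, where
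$$\mathcal Tg(u)=\int_{\mathbb R}\chi(u+v)w(v)g(v)\,dv,$$
$$\chi(v)=\frac1{1+e^{-3v}},\qquad w(v)=\frac{3\sqrt3}{2\pi}\Big(\frac{e^v+e^{2v}}{1+e^v+e^{2v}}\Big)^2e^{-0.78v}.$$

**Lemma 7.** There is a bounded function $\psi\ge c\min(1,e^{pv})$ with $\mathcal T\psi\le0.997\,\psi$.

*Proof.* Put $w_j=\frac12w(j/2)$ and
$$\psi(u)=\sum_{j\in\mathbb Z}\chi(u+j/2)\,w_jb_j,$$
with $b_j$ as in the table. Keeping a single term gives the stated lower bound.

| $j$ | $b_j$ | $w_j$ (rounded) | upper bound for $\psi(j/2)$ |
|---|---|---|---|
| $\le-6$ | 0.120 | total 0.02324 | 0.114 |
| $-5$ | 0.170 | 0.01934 | 0.167 |
| $-4$ | 0.242 | 0.03491 | 0.240 |
| $-3$ | 0.340 | 0.06124 | 0.338 |
| $-2$ | 0.465 | 0.10109 | 0.461 |
| $-1$ | 0.602 | 0.14875 | 0.597 |
| $0$ | 0.734 | 0.18378 | 0.728 |
| $1$ | 0.842 | 0.18535 | 0.834 |
| $2$ | 0.915 | 0.15696 | 0.906 |
| $3$ | 0.958 | 0.11849 | 0.947 |
| $4$ | 0.980 | 0.08415 | 0.968 |
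| $\ge5$ | 1 | total 0.18119 | 0.985 |

The last column is obtained by direct summation. Since $\psi$ is increasing, the first and last rows require only $\psi(-3)$ and $\psi(+\infty)$. Since $w_j\le0.414\min(e^{-0.39j},e^{0.61j})$, the terms with $|j|>30$ contribute less than $10^{-5}$. The table shows that $\psi(j/2)\le0.995\,b_j$ for every $j$.

We now compare the integral with the sum. Fix $u$ and set $F(v)=\chi(u+v)w(v)\psi(v)$. For $|y|\le\pi/4$ and $z=xe^{iy}$ with $x>0$,
$$|1+z^3|\ge(1+x^3)\cos(3y/2),\qquad|1+z+z^2|\ge(1+x+x^2)\cos y.$$
So $F$ is analytic in this strip, and
$$|F(v+iy)|\le2\cos(3\pi/8)^{-2}F(v)\le14F(v).$$
Shifting the contour gives $|\widehat F(\xi)|\le14e^{-\pi|\xi|/4}\int F$. By Poisson summation,
$$\tfrac12\sum_jF(j/2)\ge\Big(1-\frac{28}{e^{\pi^2}-1}\Big)\int F\ge0.9985\int F.$$
The left side is at most $0.995\,\psi(u)$, and $0.995/0.9985<0.997$. ∎

Since $1/2<\sigma<3/2$, the number $G_0(0,1)=G_0(1,0)$ is finite. Monotonicity and homogeneity give $g_0\le C\min(1,e^{pv})\le C\psi$. Hence $g_k(0)\le C(0.997)^k$, and
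$$\mathbb E\sum_{H\text{ in generation }k}(\text{perimeter of }H)^\sigma\le C(0.997)^k.\tag{5}$$

### 3.3. The dimension of $P$

A weight $2$ disk with its internal LQG metric is a free Brownian disk [MS2, GM2]. Its distances scale as the square root of its perimeter. Its boundary, parametrized by length, is Hölder continuous of every order below $1/2$ [GM1].

At unit perimeter, its diameter has a finite moment of order $2\sigma<2$. Indeed, in the encoding of the pointed disk [BM], the diameter is at most twice the range of the labels, whose tail is $O(r^{-2})$. Removing the point weights the law by the reciprocal of the area, which has all moments. Hölder's inequality gives the claim.

By (5), the sum of the $2\sigma$-th powers of the LQG diameters of the beads in generation $k$ tends to zero almost surely. Thus $P\setminus\bigcup_HE_H$ has dimension at most $2\sigma$ in the LQG metric.

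In the length parametrization of the retained side, $E_H$ is a closed null set whose gaps satisfy $\sum r_i^\sigma<\infty$. Its $\varepsilon$-neighbourhood has measure at most $2\varepsilon+\sum\min(r_i,2\varepsilon)=O(\varepsilon^{1-\sigma})$, so it has dimension at most $\sigma$. By Hölder continuity, $E_H$ also has LQG dimension at most $2\sigma$.

So the LQG dimension $\Delta$ of $P$ is at most $1.78$. The set $P$ is determined by $\Gamma$, hence is independent of the field. The field is locally absolutely continuous with respect to a Gaussian free field. The KPZ formula of Gwynne and Pfeffer [GP] for independent sets therefore gives
$$\dim P=\frac56\Delta-\frac1{12}\Delta^2\le\frac56(1.78)-\frac1{12}(1.78)^2=1.2193.$$
This proves the upper bound in Theorem 1. ∎

## 4. Chemical distances on random triangulations

### 4.1. The model

Let $\mathbb T_N$ be a coloured rooted triangulation with a not necessarily simple boundary of length $N$, all of whose boundary vertices are open. Self-loops and multiple edges are allowed. Its law is proportional to $z_0^{\#\text{triangles}}2^{-\#\text{vertices}}$, where $z_0=432^{-1/4}$. Let $\mathcal C$ be the open cluster of the boundary. We use three known decompositions.

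**Blocks** [CK]. The triangulation $\mathbb T_N$ is a tree of *blocks* with simple boundary. Their perimeters are distributed as the nonzero terms among $N+1$ i.i.d. variables conditioned to sum to $N$. The common law $\nu$ has mean $1$, and $\nu(\ell)\sim C\ell^{-5/2}$. Given the perimeters, the blocks are independent critical Boltzmann triangulations of polygons, with fair independent colours inside.

**Cores** [AS, AlHS]. A block of perimeter $\ell\ge3$ has mean size $O(\ell^2)$. Deleting its self-loops with their interiors, and collapsing the resulting two-sided faces, gives its *core*. The core is a critical Boltzmann loopless triangulation, and its size divided by $\ell^2$ converges in law to a positive variable. The block is recovered by replacing the edges of the core with i.i.d. pieces of finite mean size.

**Islands** [BCM, CK]. The law of $\mathcal C$ is $W_N^{-1}\prod_fq_{\deg f}$, with the product over inner faces. For $\tau=(\sqrt2z_0)^{-1}$,
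$$q_k\sim C\tau^{-k}k^{-5/3},\qquad W_N\sim C'\tau^NN^{-5/3}.\tag{6}$$
Given $\mathcal C$, the contents of its faces, called *islands*, are independent. Apart from the empty triangle, an island of degree $k$ is a ring of triangles around a colour-reversed copy of $\mathbb T_j$. Here $j$ has law proportional to $\binom{k+j-1}{j}(2\tau)^{-j}W_j$. The boundary of this copy is closed, connected, and adjacent to every vertex of the face.

Call an island *$A$-rich* if its copy of $\mathbb T_j$ has a block of perimeter at least $3$ whose core has at least $A$ inner vertices.

**Lemma 8.** We have $\mathbb E|\mathbb T_N|\le CN^{4/3}$. The largest block perimeter, divided by $N^{2/3}$, is tight in $(0,\infty)$. An island of degree $k$ has mean size at most $Ck^{4/3}$, and for $A\ge1$ it fails to be $A$-rich with probability at most $C\exp(-ckA^{-3/4})$.

*Proof.* Let $\Sigma_N$ be a sum of $N$ independent variables of law $\nu$. The stable local limit theorem gives $\mathbb P(\Sigma_{N+1}=N)\asymp N^{-2/3}\asymp\max_i\mathbb P(\Sigma_N=i)$. The expected sum of the squared perimeters is
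$$(N+1)\sum_\ell\ell^2\nu(\ell)\frac{\mathbb P(\Sigma_N=N-\ell)}{\mathbb P(\Sigma_{N+1}=N)}\le CN^{4/3},$$
as one sees by splitting the sum at $\ell=N^{2/3}$. This bounds the mean size and the largest perimeter from above.

The first $\lfloor N/2\rfloor$ conditioned variables have bounded density with respect to independent ones. An independent variable exceeds $\sqrt A$, and produces a core with at least $A$ inner vertices, with probability at least $cA^{-3/4}$. So $\mathbb T_N$ has no such block with probability at most $C\exp(-cNA^{-3/4})$.

Finally, (6) and the law of $j$ give $\mathbb Ej^{4/3}\le Ck^{4/3}$ and $\mathbb P(j<k/2)\le Ce^{-ck}$. The statements about islands follow. ∎

### 4.2. The slice encoding

Let $\mathbb P^\bullet$ be the law biased by the number $|\mathcal C|$ of vertices of $\mathcal C$, with a uniformly marked vertex $v_*\in\mathcal C$. The slice decomposition [BDG, BG] encodes $(\mathcal C,v_*)$ by an ordered forest, as follows.

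Each node is an oriented edge of $\mathcal C$. Its *type*, in $\{-1,0,1\}$, is the increment of $d(v_*,\cdot)$ along it. Its *label* $\lambda$ is the average of $d(v_*,\cdot)$ at its endpoints. The roots are the $N$ successive boundary edges. Each inner face, of degree $k$, is attached to one node, its *base*. The children of this node are the other $k-1$ sides of the face, and their types sum to the type of the base. We say that the base has *degree* $k$. All other nodes have degree $0$.

The nodes of degree $0$, in depth-first order, trace the contour of a spanning tree of geodesics to $v_*$. Every node spans an interval of this contour, whose ends are the endpoints of that node. In particular:

**(G)** The distance between two vertices on the contour is at most twice the oscillation of the labels between them, plus $2$.

Give the types $1,0,-1$ the weights $1,S,R$, where $(R,S)$ is the least positive solution of
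$$R=1+\sum_kq_k[z^{-1}](z+S+R/z)^{k-1},\qquad S=\sum_kq_k[z^0](z+S+R/z)^{k-1}.$$
Under $\mathbb P^\bullet$ the forest is a multitype Galton–Watson forest. Nodes of type $1$ have degree $0$. The offspring laws of types $-1$ and $0$, which we call *fertile*, are given by the terms of these two equations, divided by $R$ and $S$ respectively. The pointed partition function is $W_N^\bullet=[z^0](z+S+R/z)^N$.

By Lemma 8, $1\le W_N^\bullet/W_N=\mathbb E|\mathcal C|\le CN^{4/3}$. Hence $S+2\sqrt R=\tau$. Let $Y$ be the lazy symmetric walk with $\mathbb P(Y_1=\pm1)=\sqrt R/\tau$ for each sign. The types of the roots, and of each family of children given its size, are the steps of a bridge of $Y$. By (6),
$$\mathbb E|\mathcal C|\asymp N^{7/6},\qquad\mathbb P^\bullet(\text{a fertile node has degree }k)\asymp k^{-13/6}\quad(k\to\infty).\tag{7}$$

The mean matrix of the fertile types has spectral radius $1$. It is at most $1$ because the forest is finite. If it were smaller, we would have $\mathbb E|\mathcal C|\le\mathbb E^\bullet|\mathcal C|=O(N)$, contradicting (7).

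### 4.3. Two distance estimates

**Lemma 9.** Let $a,r>0$ and let $N$ be large. The probability that some cycle of $\mathcal C$, of diameter at most $r\sqrt N$ in the metric of $\mathcal C$, surrounds an island with at least $aN^{4/3}$ vertices is at most $Cr^{1/3}/a$.

*Proof.* Take a breadth-first spanning tree rooted on the cycle. The cycle is the sum modulo $2$ of fundamental cycles of length at most $G=3r\sqrt N$. One of these separates the face from the outer face.

Consider maps with two rooted faces of degrees $N,k$ whose shortest separating cycle has length $g$. By [BGM, Theorem 2.2, Proposition 2.4 and Remark 2.10], their total weight is
$$gR^g\,[z^g](z+S+R/z)^N\,[z^g](z+S+R/z)^k=g\,\tau^{N+k}\,\mathbb P(Y_N=g)\,\mathbb P(Y_k=g).$$
Multiply by $q_k/(kW_N)$ and sum over $g\le G$. The expected number of faces of degree $k$ with such a separating cycle is at most
$$CN^{7/6}k^{-8/3}\min(k^{1/2},G^2k^{-1/2}).$$
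By Lemma 8, the island has $aN^{4/3}$ vertices or more with probability at most $Ca^{-1}(k/N)^{4/3}$. Summing over $k$ gives $Ca^{-1}N^{-1/6}G^{1/3}$. ∎

**Lemma 10.** Fix $0<\delta<1/10$ and put $t_L=(N/L)^\delta$. There are $x_0,c_0,C>0$ such that, for large $N$, the following holds with $\mathbb P$-probability at least $c_0$. For some choice of $v_*$ and every dyadic $L\in[\sqrt N,x_0N]$, every vertex of $\mathcal C$ is within distance $Ct_L^2\sqrt L$ of the base of a face whose island is $(L/t_L)^{4/3}$-rich.

*Proof.* We work under $\mathbb P^\bullet$ until the last step.

**Step 1: ancestral lines.** For a node $e$, let $\mathcal K_L(e)$ consist of $e$ and the descendants reached by passing only to children of nodes of degree less than $L$.

Normalize the mean offspring kernel by its positive right eigenvector. This defines a Markov chain that records, at each step, the type of a fertile child, the degree $k$ of its parent, and the label increment $\Delta$. Expected numbers of fertile descendants with a given ancestry are comparable to the corresponding probabilities for this chain. At least half the children of any node are fertile. So (7) gives, uniformly in the current type,
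$$\mathbb P(k\ge L)\asymp L^{-1/6},\qquad\mathbb E[k;\,k<L]\le CL^{5/6}.$$

The increment $\Delta$ is half the difference between the sums of the types of the earlier and the later siblings. Given $k$ and the types of parent and child, it is symmetric. Hoeffding's inequality for sampling without replacement gives $\mathbb E[e^{\zeta\Delta}\mid k]\le e^{\zeta^2k}$. For $\zeta=\pm c'/\sqrt L$ with $c'$ small, it follows that
$$\mathbb E[e^{\zeta\Delta};\,k<L]\le1-cL^{-1/6}.$$
Summing over generations gives, for fertile $e$,
$$\mathbb E\,\#\{\text{fertile }f\in\mathcal K_L(e)\}\asymp L^{1/6},\tag{8}$$
$$\mathbb E\,\#\{\text{fertile }f\in\mathcal K_L(e):|\lambda(f)-\lambda(e)|>t\sqrt L\}\le CL^{1/6}e^{-ct}.\tag{9}$$

Let $\mathcal N$ count the nodes of degree at least $L$ in $\mathcal K_L(e)$. By (7) and (8), $\mathbb E\mathcal N\asymp L^{-1}$. Splitting pairs at their last common ancestor gives
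$$\mathbb E[\mathcal N(\mathcal N-1)]\le CL^{1/6}L^{5/6}L^{-2}=C/L.$$
The second moment method yields
$$\mathbb P(\mathcal N>0)\ge c/L.\tag{10}$$

**Step 2: excluding bad events.** Let $\mathcal G$ be the event that all degrees are less than $KN$. The first moment of $\mathcal N$ shows that $\mathbb P^\bullet(\mathcal G^c)\le C/K$. Fix $K$ so that this is at most $1/8$. Constants may now depend on $K$. By (7) and (8),
$$\mathbb E^\bullet[|\mathcal C|;\mathcal G]\le CN^{7/6},\qquad\mathbb E^\bullet[\#\{\text{nodes of degree }k\};\mathcal G]\le CN^{7/6}k^{-13/6}.$$
These counts, and those below, are made over the sets $\mathcal K_{KN}(\text{root})$. Those sets exhaust the forest on $\mathcal G$, and membership in them depends only on strict ancestors.

Let $e^L$ be the oldest ancestor of $e$, possibly $e$ itself, with $e\in\mathcal K_L(e^L)$. It is a root or a child of a node of degree at least $L$.

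For dyadic $L\le N$, put $t=t_L$. Cut the list of roots, and the list of children of each node of degree at least $L/2$, into consecutive *groups* of size $\lceil tL\rceil$, the last possibly shorter. The expected number of groups is at most $C(N/L)^{7/6}$. Consider the following bad events.

1. A node $f$ of degree in $[L/2,L)$ has $|\lambda(f)-\lambda(f^L)|>t\sqrt L$.
2. The labels in some group oscillate by more than $t^2\sqrt L$.
3. $L\ge\sqrt N$, and some full group with oscillation at most $t^2\sqrt L$ has no member or descendant of degree at least $L$.
4. $L\ge\sqrt N$, and some island of degree at least $L$ is not $(L/t)^{4/3}$-rich.

Each occurs together with $\mathcal G$ with probability at most $C(N/L)^{7/6}e^{-ct}$:

- For event 1, the expected number of candidates for $f^L$ is at most $CN^{7/6}L^{-1/6}$. Apply (9), with a further factor $CL^{-7/6}$ for the degree of $f$.
- For event 2, use the Gaussian maximal inequality for bridges of $Y$.
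- For event 3, the oscillation bound forces at least a third of the group to be fertile when $N$ is large. Apply (10) independently to these nodes.
- For event 4, use Lemma 8.

Choose $x_0$ so small that the sum of these bounds over dyadic $L\le x_0N$ is at most $1/8$.

**Step 3: distances.** Assume that $\mathcal G$ holds and no bad event occurs for $L\le x_0N$. If $e^{L/2}\ne e^L$, then $e^{L/2}$ is a child of a node $f$ of degree in $[L/2,L)$, with $f^L=e^L$. As events 1 and 2 fail, $|\lambda(e^{L/2})-\lambda(e^L)|\le Ct_L^2\sqrt L$. Since $e^1=e$, summing over scales gives
$$|\lambda(e)-\lambda(e^L)|\le Ct_L^2\sqrt L\quad\text{for every node }e.\tag{11}$$

Now let $L\ge\sqrt N$ and start at any edge $e$ of the contour. Follow the contour until it first meets an end of the interval of a node of degree at least $L$. If $e^L$ is a root, move towards the side with more roots. As event 3 fails, we pass through at most three groups of siblings of $e^L$. For every edge $e'$ traversed, $(e')^L$ lies in one of these groups. By (11) and the failure of event 2, the labels along the way oscillate by at most $Ct_L^2\sqrt L$. Property (G) and the failure of event 4 give the required face.

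**Step 4: removing the bias.** With $\mathbb P^\bullet$-probability at least $1/2$, the conclusion holds and $|\mathcal C|\le CN^{7/6}$. On this event, $d\mathbb P/d\mathbb P^\bullet=\mathbb E|\mathcal C|/|\mathcal C|\ge c$ by (7). ∎

## 5. The lower bound

### 5.1. Embedding the triangulation

Let $M_N$ be the core of a block of $\mathbb T_N$ with largest perimeter. It has order $N^{4/3}$ edges. The pieces replacing its edges have finite mean, so with high probability each self-loop of this block encloses $o(N^{4/3})$ vertices.

Let $\varphi_N$ be the Cardy embedding of $M_N$, composed with a conformal map onto $\mathbb D$. It does not depend on the colours. By Holden and Sun [HS, Theorems 1.3 and 1.6, and the proof of the former], the following converge jointly in law under $\varphi_N$:

- the rescaled graph metric, uniformly, to the LQG metric of a $\sqrt{8/3}$-quantum disk $(\mathbb D,h)$;
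- the boundary curve, to $\partial\mathbb D$;
- the rescaled counting measure, to the area measure $\mu_h$;
- the loops of any finite number of conditionally independent colourings, to independent copies of CLE$_6$ that are independent of $h$.

Using Lemma 8, pass to a subsequence and a coupling with almost sure convergence. Let $\Gamma$ be the limit of the loops. Let $\mu$ be the limit of $N^{-4/3}$ times the counting measure. It is a positive finite random multiple of $\mu_h$.

We need one topological consequence.

**(W)** Fix $r>0$ and let $N$ be large. Suppose the image of a cycle or interface loop of $M_N$ stays at distance at least $r$ from $\partial\mathbb D$ and from $\varphi_N(v)$. Then $v$ is inside the curve if and only if the image winds around $\varphi_N(v)$.

To see this, extend $\varphi_N$ continuously over the faces, with vanishing oscillation on each. By the metric convergence, points with close images are joined by paths with small images. So all preimages of $\varphi_N(v)$ lie on the same side of the curve. The image of the other side gives a homotopy, avoiding $\varphi_N(v)$, to a point or to the boundary curve. This proves (W). In particular, nesting of macroscopic loops is preserved in the limit.

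### 5.2. Proof that $\beta\ge17/16$

Put $\xi(s)=\frac{10}3s-\frac43s^2$, so that $\xi(3/8)=17/16$. Suppose $\beta<17/16$. Choose $\theta>\beta$ and a small $\delta>0$ such that
$$\xi(s)>\theta+\delta,\qquad\text{where }s=\frac{3(1-4\delta)}{8(1+\delta)}.$$
Take $c_0$ from Lemma 10 and put $\eta=c_0/10$. For small dyadic $\varepsilon$, choose a barrier $(\mathcal P,I)$ around a loop $\gamma_0$ as in Proposition 5, **as a function of $\Gamma$ alone**. Set $\mathcal P=\varnothing$ if there is none. We let $N\to\infty$ first and $\varepsilon\to0$ afterwards.

**Step 1: the barrier carries a cycle of large chemical diameter.** Let $C_0$ be the outermost closed cluster of $M_N$ corresponding to $\gamma_0$. Let $V_I$ be the set of vertices mapped into $I$ at distance more than $\varepsilon/10$ from $F$. Let $J$ be the component containing $C_0$ of the set of vertices that are closed or in $V_I$.

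Consider any other closed cluster in $J$. Its outer loop does not surround $C_0$. So a path in $J$ crosses that loop, at an edge whose open endpoint lies in $V_I$. By the barrier property and loop convergence, this loop stays within $o(1)$ of $I\cup F$. The same holds for the outer loop of $C_0$.

Every vertex on the exterior boundary of $J$ is therefore within $o(1)$ of $I\cup F$. It is also open and not in $V_I$. Hence it is mapped into $2B$ for some $B\in\mathcal P$.

These vertices contain an open cycle $\mathfrak c_N$ surrounding $C_0$. The cycle belongs to $\mathcal C$, because $C_0$ is outermost.

There are finitely many loops of diameter at least $\rho$, and each winds around a set of positive $\mu$-measure. By (W), there is $a>0$ such that, outside an event of probability $\eta+o(1)$, the island containing $C_0$ has at least $aN^{4/3}$ vertices. Lemma 9 now gives $c_1>0$ such that
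$$\mathbb P\big(\mathcal P\ne\varnothing,\ \operatorname{diam}_{\mathcal C}\mathfrak c_N\ge c_1\sqrt N\big)\ge1-3\eta-o(1).\tag{12}$$
Neither $a$ nor $c_1$ depends on $\varepsilon$.

**Step 2: there are few disjoint arms.** Consider the annuli $4B\setminus2B$ and $9B\setminus5B$, for cells $B$ at distance at least $\rho$ from $\partial\mathbb D$. By RSW, with probability at least $c$, a CLE$_6$ has a loop in the interior of a given annulus that winds around its centre.

Convergence for two independent colourings implies that the conditional law of the loops, given $(M_N,\varphi_N)$, converges in probability to the law of CLE$_6$. So, by (W), with probability tending to one each annulus has conditional probability at most $1-c/2$ of a monochromatic crossing.

Conditionally on $(M_N,\varphi_N)$, the colours are independent. Put $k=\lceil\varepsilon^{-\delta}\rceil$. By the BK inequality, the probability that one of these annuli has $k$ disjoint monochromatic crossings is at most $C\varepsilon^{-2}e^{-ck}+o(1)$.

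**Step 3: each cell contributes little distance.** Assume that no annulus has $k$ such crossings, and that the event of Lemma 10 holds. For $B\in\mathcal P$, let $L$ be the smallest dyadic number with
$$(L/t_L)^{4/3}>2\mu(10B)N^{4/3}.$$
The measure $\mu$ has full support and no atoms. So $L\in[\sqrt N,x_0N]$ for all these cells, with probability tending to one in our order of limits. The distance bound in Lemma 10 is then at most
$$r_B:=C\mu(10B)^s\sqrt N.$$

We claim that $\mathfrak c_N$ does not have $2k$ vertices mapped into $2B$ at mutual $\mathcal C$-distance more than $3r_B$. Otherwise Lemma 10 gives $2k$ disjoint open paths from these vertices to the bases of distinct faces with rich islands.

Each path either crosses $4B\setminus2B$ or ends in $4B$. In the second case, its endpoint has a closed neighbour in the island. This neighbour is joined by a closed path to the boundary cycle of a block whose core has more than $2\mu(10B)N^{4/3}$ inner vertices. That block is too large to lie inside a self-loop, so these vertices belong to $M_N$. Since the base point of a self-loop is a cut vertex, the paths can also be taken in $M_N$.

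The closed cycle cannot be mapped into $9B$. If it were, (W) would place all the enclosed vertices in $10B$, which contains only $(\mu(10B)+o(1))N^{4/3}$ vertices at most. So the island contains a closed crossing of $9B\setminus5B$.

One of the two annuli thus has $k$ disjoint crossings, which proves the claim.

Consequently, the part of $\mathfrak c_N$ mapped into $2B$ is covered by $2k$ balls of $\mathcal C$ of radius $3r_B$. As $\mathfrak c_N$ is connected,
$$\operatorname{diam}_{\mathcal C}\mathfrak c_N\le C\varepsilon^{-\delta}\sqrt N\sum_{B\in\mathcal P}\mu(10B)^s.$$
Combining this with (12), for some $c_2>0$ and all small $\varepsilon$,
$$\mathbb P\Big(\varepsilon^{-\delta}\sum_{B\in\mathcal P}\mu(10B)^s\ge c_2\Big)\ge c_0/2.\tag{13}$$

**Step 4: the barrier is independent of the field.** For the $\sqrt{8/3}$-LQG measure $\mu_0$ of a zero-boundary Gaussian free field, the standard moment bound is
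$$\mathbb E\,\mu_0(10B)^s\le C\varepsilon^{\xi(s)},$$
uniformly on compact subsets of $\mathbb D$ [RV]. If this field is independent of $\Gamma$, then
$$\mathbb E\Big[\varepsilon^{-\delta}\sum_{B\in\mathcal P}\mu_0(10B)^s\Big]\le C\varepsilon^{\xi(s)-\theta-\delta}\longrightarrow0.$$
The field $h$ is independent of $\Gamma$, and on compact sets its law is absolutely continuous with respect to that of the free field. So the sum in (13) tends to zero in probability, a contradiction. This completes the proof of Theorem 1. ∎
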